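\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}^1}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Rc}{\mathcal{R}}

\begin{document}
\title{Forced Mean Curvature Flow in Stationary Ergodic Media in 2-D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that planar mean curvature flow with uniformly positive, bounded and Lipschitz forcing homogenizes in every stationary ergodic medium. No mixing or isotropy is needed. The forcing may also change sign, provided that flat fronts advance uniformly in every direction. The effective speed is Lipschitz in the direction up to the square root of a logarithm. Under finite range of dependence we improve Feldman's error estimate for flat fronts from $t^{2/3}$ to $(t\log t)^{1/2}$, and we obtain the rate $\ep^{1/4}|\log\ep|$ for general initial data. The main tools are a pointwise Lipschitz estimate for the arrival time and a construction of correctors at locally exposed slopes.
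\end{abstract}
\maketitle

\section{Introduction}

We study the level set equation
\begin{equation}\label{e.flow}
u_t=\Delta_\perp u+c(x)|Du| \ \hbox{ in } \R^2\times(0,\infty),\qquad
\Delta_\perp u:=\operatorname{tr}\big[(I-\tfrac{Du\otimes Du}{|Du|^2})D^2u\big],
\end{equation}
where $c$ is a stationary random field. The superlevel sets of $u$ move with outward normal velocity $-\kappa+c(x)$, where $\kappa$ is the curvature. We write $\Phi_t(S)$ for the evolution of a closed set $S$, and $\Pi(e)=\{x\cdot e\le0\}$ for the half-plane with outward normal $e\in\Sph$. The homogenization problem asks whether the solutions of
\begin{equation}\label{e.eps}
u^\ep_t=\ep\Delta_\perp u^\ep+c(\tfrac x\ep)|Du^\ep|,\qquad u^\ep(\cdot,0)=u_0,
\end{equation}
converge to the solution of a deterministic equation
\begin{equation}\label{e.hom}
\bar u_t=\bar c\big(-\tfrac{D\bar u}{|D\bar u|}\big)|D\bar u|,\qquad \bar u(\cdot,0)=u_0 .
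\end{equation}

In periodic media Lions and Souganidis \cite{LS} proved this in every dimension $d$ under the condition $\inf(c^2-(d-1)|Dc|)>0$, which gives Lipschitz estimates. Caffarelli and Monneau \cite{CM} showed that $\inf c>0$ is enough in the plane and is not enough for $d\ge3$. Armstrong and Cardaliaguet \cite{AC} treated random media with finite range of dependence under the Lions--Souganidis condition.

Our starting point is the theorem of Feldman \cite{F}. For $d=2$, $\inf c>0$ and finite range of dependence, he showed that flat fronts have a speed $\bar c(e)$. The expected arrival time at distance $t$ is $t/\bar c(e)+O(t^{2/3})$, and $\bar c$ has modulus of continuity $|\log s|^{-1}$.

We remove the finite range assumption from the qualitative statement and sharpen both estimates. We also replace positivity of $c$ by the following weaker condition.

\begin{assumption}\label{as.advance}
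For each $e\in\Sph$ there is a deterministic $T<\infty$ such that $\Phi_T(\Pi(e))\supset\Pi(e)+e$ almost surely.
\end{assumption}

If $c\ge c_{\min}>0$, this holds with $T=1/c_{\min}$. Throughout the paper
\[\omega(s):=s\log^{1/2}(2+1/s).\]

\begin{theorem}\label{t.main}
Let $c:\R^2\to\R$ be stationary and ergodic, with $|c|\le\Lambda$ and $|Dc|\le\Lambda$, and suppose that Assumption \ref{as.advance} holds. There is a deterministic $\bar c:\Sph\to(0,\infty)$ with
\[|\bar c(e)-\bar c(e')|\le C\omega(|e-e'|)\]
such that, almost surely, for every bounded uniformly continuous $u_0$, the solutions of \eqref{e.eps} converge locally uniformly on $\R^2\times[0,\infty)$ to the solution of \eqref{e.hom}.
\end{theorem}

\begin{theorem}\label{t.rate}
Suppose in addition that $c$ has range of dependence $1$.
\begin{enumerate}[label=(\roman*)]
\item Let $m(x)=\inf\{t:x\in\Phi_t(\Pi(e))\}$. For $t\ge2$ and $\lambda>0$,
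\[\P\big(|m(te)-\E m(te)|>\lambda t^{1/2}\big)\le Ce^{-\lambda^2/C},\qquad
\Big|\E m(te)-\frac t{\bar c(e)}\Big|\le C(t\log t)^{1/2}.\]
\item For $k\ge1$ and $0<\ep\le\frac12$, with probability at least $1-\ep^k$, every bounded Lipschitz $u_0$ satisfies
\[\sup_{B_1\times[0,1]}|u^\ep-\bar u|\le C_k\|Du_0\|_\infty\,\ep^{1/4}|\log\ep|.\]
\end{enumerate}
\end{theorem}

There are two main steps. The first is deterministic. It was shown in \cite{CM,F} that arrival times in the plane are Lipschitz at large scales. We show that they are Lipschitz at all scales, without the Lions--Souganidis condition. The proof compares the front with a family of slowly moving arcs whose endpoints are fixed.

The second step replaces independence. We collect all slopes which touch large scale limits of solutions from above, and all which touch from below. This gives two deterministic compact sets. We prove that every locally exposed point of either set is a limit of slopes of correctors. In the plane this determines $\bar c$: across an arc of directions without correctors, the two sets must lie on opposite sides of a chord.

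\subsection{Literature}
The closest result to Theorem \ref{t.main} is due to Cardaliaguet and Souganidis \cite{CS}. Assuming Lipschitz bounds, they construct correctors at extreme points of convex hulls of sublevel sets of the effective Hamiltonian. They deduce homogenization of geometric equations when the law is rotation invariant. Proposition \ref{p.exposed} is a local form of their extreme point principle, and locality is what allows us to drop the symmetry. Averaging over translations to produce stationary objects is also the method of Damron and Hanson \cite{DH}.

Defining an effective Hamiltonian through correctors and then filling the gaps is the strategy of Davini \cite{D} and Kosygina and Yilmaz \cite{KY} for viscous equations on the line. Linear interpolation of a flux across such gaps appears for particle systems in \cite{BGRS}. For general nonconvex equations in the plane, ergodicity does not imply homogenization \cite{Z,FS,J}.

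Fischer and Ingmanns \cite{FI1,FI2} recently obtained the relative error $\ep^{1/9-}$ for arrival times from general sets. They assume isotropy and finite range of dependence, and their result holds for almost every value of an added constant forcing. They allow impenetrable obstacles, which Assumption \ref{as.advance} excludes, so neither setting contains the other. Earlier periodic results with sign-changing forcing are in \cite{DKY,CLS}.

\subsection{The threshold for positive speed and related open problems}
Add a constant $F$ to the forcing and let $\Gamma_t=\partial\Phi_t(\Pi(e))$. Let $F_{*,s}(e)$ be the infimum of those $F$ for which $\liminf_{t\to\infty}t^{-1}\inf_{x\in\Gamma_t}x\cdot e>0$. Feldman \cite[Section 1.2]{F} asked whether, in the plane, $t^{-1}\Gamma_t$ converges to a line whenever $F>\sup_eF_{*,s}(e)$.

For finite range and periodic media the answer is yes, with local convergence. Indeed, for such $F$ the event $\{\Phi_T(\Pi(e))\supset\Pi(e)+3e\}$ occurs for some integer $T$. This event is invariant under translations orthogonal to $e$. Under finite range of dependence it therefore has probability $0$ or $1$, and Assumption \ref{as.advance} follows. In a $\mathbb Z^2$-periodic medium, every translate of $\Pi(e)$ contains a lattice translate at distance at most $2$. So the assumption holds for the uniformly shifted medium. In both cases Theorem \ref{t.main} applies.

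We do not know whether $\bar c$ is always Lipschitz, and we do not claim that the exponents in Theorem \ref{t.rate} are optimal. Ergodic media in which the front leaves islands behind are not covered.

\section{Set Up and Preliminary Results}

\subsection{Viscosity solutions}
We take $\Lambda\ge2$. Equations are understood in the viscosity sense, with the usual semicontinuous envelopes at $Du=0$. We use the following standard facts about \eqref{e.flow}; see \cite{CIL,GGIS,G,CM}.
\begin{enumerate}[label=(V\arabic*)]
\item Comparison holds for semicontinuous sub- and supersolutions in bounded cylinders, and for uniformly continuous ones in the whole plane. Sub- and supersolutions are stable under half-relaxed limits.
\item Uniformly continuous data give a unique uniformly continuous solution on bounded time intervals, and $\|Du(\cdot,t)\|_\infty\le e^{\Lambda t}\|Du_0\|_\infty$. For equi-Lipschitz data, $u$ depends continuously on $(u_0,c)$ in the locally uniform topology.
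\item Continuous nondecreasing functions of solutions are solutions. A continuous $u$ is a subsolution (supersolution) exactly when all the functions $\mathbf 1_{\{u\ge a\}}$ (respectively $\mathbf 1_{\{u>a\}}$) are. The set $\Phi_t(S)=\{u(\cdot,t)\ge0\}$ depends only on $S=\{u_0\ge0\}$. The semigroup $\Phi_t$ is monotone in $S$ and in $c$.
\end{enumerate}
The corresponding facts hold for \eqref{e.hom} when $\bar c$ is continuous. Put $S^{(r)}=\{d(\cdot,S)\le r\}$. Comparison with discs gives
\begin{equation}\label{e.discs}
\Phi_t(S)\subset S^{(1+(\Lambda+1)t)},\qquad \Phi_t(\bar B_{r+(\Lambda+1)t})\supset\bar B_r\quad(r\ge1).
\end{equation}

The function $t-m(x)$ solves \eqref{e.flow} exactly when $m$ solves the arrival time equation
\begin{equation}\label{e.arrival}
-\Delta_\perp m+c(x)|Dm|=1 .
\end{equation}

\begin{lemma}\label{l.comp}
Let $O$ be bounded and open, and let $m,w\in C(\bar O)$ be a subsolution and a supersolution of \eqref{e.arrival} in $O$. Let $T\le\infty$. If $m\le w$ on $\partial O\cap\{w<T\}$, then $m\le w$ in $O\cap\{w<T\}$.
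\end{lemma}
\begin{proof}
For $h>0$, the functions $\mathbf 1_{\{w\le t\}}$ and $\mathbf 1_{\{m<t+h\}}$ are a subsolution and a supersolution of \eqref{e.flow}. They are ordered for very negative $t$, and on $\partial O$ for $t<T$. Apply (V1) and let $h\to0$.
\end{proof}

\subsection{The random medium}
The functions with $|c|,|Dc|\le\Lambda$ form a compact metric space under locally uniform convergence. Let $\P$ be the law of $c$ and $\Omega$ its support. Then $\Omega$ is compact and translation invariant. Let $\mathcal F(U)$ be the $\sigma$-algebra generated by $c|_U$. Range of dependence $1$ means that $\mathcal F(U)$ and $\mathcal F(V)$ are independent when $d(U,V)\ge1$. This implies ergodicity, and it is used only in Sections \ref{s.fluct} and \ref{s.det}.

Assumption \ref{as.advance} enters through the next lemma.

\begin{lemma}\label{l.grow}
There are $R_0\ge2$ and $T_0>0$ such that $\Phi_{T_0}(\bar B_r(z))\supset\bar B_{r+1}(z)$ for all $c\in\Omega$, $z\in\R^2$ and $r\ge R_0$.
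\end{lemma}
\begin{proof}
Let $u_e$ be the solution with data $-x\cdot e$, and let $g(e,t)=\min_{c\in\Omega}u_e(0,t)$. The function $g$ is continuous and $g\ge-\Lambda t$. By translation invariance $u_e(x,t)\ge g(e,t)-x\cdot e$, so $g$ is superadditive in $t$. The inclusion in Assumption \ref{as.advance} is a closed condition on $c$, so it holds on all of $\Omega$. Thus each $e$ has a $T$ with $g(e,T)\ge1$. By compactness of $\Sph$ and superadditivity, $g(e,t)\to\infty$ uniformly in $e$. Fix $T_0$ with $g(\cdot,T_0)\ge2$.

As $R\to\infty$, the data $R-|x+Re|$ converge locally uniformly to $-x\cdot e$. By (V2) and compactness there is $R\ge2$ for which the corresponding solution is at least $1$ at $(0,T_0)$, for all $e$ and $c$. Hence $\Phi_{T_0}(\bar B_{R-1}(y))\supset\partial B_R(y)$ for all $y$. If $r\ge R_0:=2R$, each point of $\bar B_{r+1}(z)$ lies on a circle $\partial B_R(y)$ with $\bar B_{R-1}(y)\subset\bar B_r(z)$.
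\end{proof}

\subsection{Notations}
Universal constants, usually written $C$, depend only on $\Lambda$, $R_0$ and $T_0$. If $c\ge c_{\min}>0$, one can take $R_0=2+2/c_{\min}$ and $T_0=2/c_{\min}$. We write $\hat p=p/|p|$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.

\section{Properties of the Arrival Time}\label{s.arrival}
This section is deterministic, and $c\in\Omega$ is fixed.

\subsection{The arrival time problem}
The evolution of a closed set need not be monotone in time. To make it so, we raise the forcing near the set. For nonempty closed $S$ let
\[c_S(x)=\max\big\{c(x),\ \Lambda-\Lambda\, d(x,S^{(R_0+1)})\big\}.\]
This function obeys the same bounds as $c$ and is nondecreasing in $S$. It equals $\Lambda$ on $S^{(R_0+1)}$ and equals $c$ outside $S^{(R_0+3)}$. Let $\Phi^S_t$ be the flow with forcing $c_S$, and set
\[S_t=\Phi^S_t(S^{(R_0)}),\qquad m_S(x)=\inf\{t\ge0:x\in S_t\}.\]

\begin{theorem}\label{t.reg}
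We have $S_t=\{m_S\le t\}$, and the following hold with universal $N$ and $C$.
\begin{enumerate}[label=(\roman*)]
\item The function $m_S$ is $N$-Lipschitz, vanishes on $S$, and solves \eqref{e.arrival} outside $S^{(R_0+3)}$. Also $m_S\ge d(\cdot,S)/C-C$.
\item $\Phi_t(S)\subset S_t\subset\Phi_t(S^{(C)})$ for all $t\ge0$.
\item If $S\subset S'$, then $m_{S'}\le m_S$. If $S_a\subset S'$, then $m_{S'}\le(m_S-a)_+$. If $S'\subset S_a$, then $m_S\le m_{S'}+a+C$.
\item If $S$ is compact, changing $c$ outside $(S_t)^{(1)}$ does not change $S_s$ for $s\le t$. For general $S$, $m_{S\cap\bar B_n}\downarrow m_S$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

The main point is the Lipschitz bound. The next two subsections use only the bounds on $c$ and the conclusion of Lemma \ref{l.grow}, so there we may translate and rotate freely.

\subsection{Large scale estimate}
The following is the argument of Caffarelli and Monneau \cite[Proposition 6.1]{CM}, with the growing discs of Lemma \ref{l.grow} in place of their travelling balls.

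\begin{lemma}\label{l.fill}
There are universal $R_1$ and $\tau$ such that every continuous solution $m$ of \eqref{e.arrival} in $B_{R_1}(x_0)$ satisfies $m\le m(x_0)+\tau$ in $B_2(x_0)$.
\end{lemma}
\begin{proof}
Take $x_0=0$ and $t_0=m(0)+1$. By \eqref{e.discs} there is a universal integer $L$ with $\Phi_t(\bar B_{R_0}(z))\subset B_{L/2}(z)$ for $t\le T_0+1$. Put $R_1=4L$.

A supersolution has no local minimum. Hence $\{m<t_0\}$ contains a simple polygonal arc from $0$ to the boundary of $[-L,L]^2$. After a rotation, a subarc $\Gamma\subset[0,L]\times[-L,L]$ cuts the rectangle $(0,L)\times(-3L,3L)$ into a lower part and an upper part $U$. Let $z_j=(L/2,j-2L)$. We claim that
\[\bar B_{R_0}(z_j)\cap\bar U\subset\{m<t_0+jT_0\}\qquad(0\le j\le4L).\]
For $j=0$ the left side is empty. To pass from $j$ to $j+1$, compare $\Phi_t(\bar B_{R_0}(z_j))$ with $\{m<t_0+jT_0+t\}$ in $U$. The first set meets $\partial U$ only on $\Gamma$, where $m<t_0$. So (V1) and Lemma \ref{l.grow} give the claim.

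The last disc lies in $U$. We move it to the origin in at most $3L$ steps of length at most $1$, using the same comparison in $B_{3L}$. This gives $m<t_0+7LT_0$ on $\bar B_{R_0}$.
\end{proof}

\subsection{Pointwise Lipschitz estimate}
Gradient bounds by counting intersections with special solutions are classical for curves, see Angenent \cite{An}. Our fronts may be singular and may collide, so we use a winding number argument which needs only Lemma \ref{l.comp}.

\begin{proposition}\label{p.lip}
Let $m$ be a continuous solution of \eqref{e.arrival} in $B_{R_1+1}(x_0)$ which is differentiable at $x_0$. Then $|Dm(x_0)|\le C$.
\end{proposition}
\begin{proof}
Normalize so that $x_0=0$, $m(0)=0$ and $Dm(0)=(0,\lambda)$ with $\lambda\ge0$. Put $T=\tau+2$, $A=3\Lambda$ and $\ell=1/(48\Lambda)$.

1. \emph{Pinned arcs.} For $b\in\R$ and $|\beta|\le\frac12$ consider the equation for a moving graph,
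\begin{equation}\label{e.graph}
\gamma_t=\frac{\gamma_{\xi\xi}}{1+\gamma_\xi^2}+c(\xi,\gamma)(1+\gamma_\xi^2)^{1/2}\qquad(|\xi|<\ell,\ t>-T),
\end{equation}
with $\gamma=b+\beta\xi-A(\ell^2-\xi^2)$ on the parabolic boundary. At first replace $\gamma_\xi^2$ by $\gamma_\xi^2\wedge1$. The problem is then uniformly parabolic. It has a unique solution, classical inside and continuous up to the boundary \cite{Li}.

The function $b+\beta\xi+A(\ell^2-\xi^2)$ is a supersolution. The function $b+\beta\xi-(A-t-T)(\ell^2-\xi^2)$ is a subsolution for $t+T\le1$. Comparison, also with time translates, gives
\[|\gamma-b-\beta\xi|\le A(\ell^2-\xi^2),\qquad \gamma_t\ge0 .\]
Thus $\gamma_{\xi\xi}\ge-3\Lambda$, and $|\gamma_\xi-\beta|\le2A\ell$ at $\xi=\pm\ell$. Therefore $|\gamma_\xi-\beta|\le12\Lambda\ell=\frac14$ everywhere, and $\gamma$ solves \eqref{e.graph}.

The diffusion term is $(\arctan\gamma_\xi)_\xi$. So the difference of two solutions satisfies a linear uniformly parabolic equation in divergence form, with universally bounded coefficients. It follows that $\gamma$ depends continuously on $(b,\beta)$ and is strictly increasing in $b$. There is thus a unique $b(\beta)$, continuous in $\beta$, for which $\gamma(0,0)=0$. Call this solution $\gamma^\beta$. Its graphs lie in $B_1$.

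For $0<h\le1$, the difference quotient $h^{-1}(\gamma(\xi,t+h)-\gamma(\xi,t))$ is a nonnegative solution of such a linear equation. At $t=-T$ it is at least $\ell^2-\xi^2$. We compare it with the solution having initial data $\ell^2-\xi^2$ and zero lateral data. The H\"older estimate up to the initial time and the Harnack inequality \cite[Chapter VI]{Li} give $\gamma^\beta_t>0$ in the interior, and
\[\gamma^\beta_t(0,t)\ge v_0\qquad(|t|\le1)\]
with a universal $v_0>0$. The graphs for $-T<t<1$ therefore foliate an open region. In it, $\mu(\xi,\gamma^\beta(\xi,t))=t$ defines a continuous solution $\mu$ of \eqref{e.arrival}.

2. \emph{The difference of the arrival times.} Suppose that $\lambda v_0>1$. Define
\[Z_\beta(\xi,t)=m(\xi,\gamma^\beta(\xi,t))-t,\]
which is $m-\mu$ in the coordinates $(\xi,t)$. It is continuous in $(\beta,\xi,t)$. It is decreasing in $t$ on the sides $\xi=\pm\ell$, since the endpoints are fixed. It is positive at $t=-T$, since $m\ge-\tau$ in $B_1$ by Lemma \ref{l.fill}.

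Let $P=(0,h)$ and $Q=(0,-h)$. As $m(x)=\lambda x_2+o(|x|)$, for small $h$ we have $Z_\beta(P)>0>Z_\beta(Q)$ for all $\beta$. At the origin $Z_{\pm1/2}$ is differentiable, with $\partial_tZ_{\pm1/2}>0$ and $\pm\partial_\xi Z_{\pm1/2}>0$. Choosing $K$ large and then $h$ small, we may also arrange that $Kh<\ell$ and
\begin{equation}\label{e.segments}
Z_{\pm1/2}<0\ \hbox{ on the segment from $Q$ to }(\mp Kh,h).
\end{equation}

Let $D=[-\ell,\ell]\times[-T,h]$. We claim that for every $\beta$:
\begin{enumerate}[label=(\alph*)]
\item a path in $D\cap\{Z_\beta>0\}$ joins $P$ to the bottom of $D$;
\item a path in $D\cap\{Z_\beta<0\}$ joins $Q$ to $\partial D$.
\end{enumerate}
Suppose (a) fails. Then the component of $P$ in $D\cap\{Z_\beta>0\}$ misses the bottom, and by monotonicity it misses the sides. Put $a=Z_\beta(P)/2$. Let $O$ be the part in $\{t<h\}$ of the component of $P$ in $D\cap\{Z_\beta>a\}$. This is a nonempty open set whose closure corresponds to a compact part of the foliated region. We have $m=\mu+a$ on $\partial O\cap\{\mu<h\}$. Lemma \ref{l.comp} gives $m\le\mu+a$ in $O$, which is false.

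If (b) fails, the component of $Q$ in $D\cap\{Z_\beta<Z_\beta(Q)/2\}$ is compactly contained in the interior of $D$. This contradicts Lemma \ref{l.comp}, with the roles of $m$ and $\mu$ exchanged.

3. \emph{Winding number.} Take a path as in (a). Close it along $\partial D$ by going left along the bottom, up the left side, and along the top to $P$. Let $W$ be the winding number of this loop about $Q$.

Two such loops differ by a closed curve in $D\cap\{Z_\beta>0\}$. By (b), $Q$ lies in the unbounded component of the complement of that curve. So $W$ depends only on $\beta$. A path admissible for $\beta$ is admissible for nearby parameters, so $W$ is constant on $[-\frac12,\frac12]$.

Now extend the segments in \eqref{e.segments} vertically upward to infinity. For $\beta=-\frac12$ the extended segment misses the loop, so $W=0$. For $\beta=\frac12$ it crosses the loop exactly once, on the top of $D$, so $W=\pm1$. This contradiction shows that $\lambda\le1/v_0$.
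\end{proof}

\begin{proof}[Proof of Theorem \ref{t.reg}]
Discs centered in $S$ with radius in $[R_0,R_0+1]$ expand under $\Phi^S$ with speed at least $1$. So $S_h\supset S^{(R_0+h)}$ for $h\le1$. Hence $S_t$ increases and $S_t=\{m_S\le t\}$. Let $u$ be the solution with forcing $c_S$ and data $-(d(\cdot,S^{(R_0)})\wedge1)$. For $0<h<1$,
\begin{equation}\label{e.nofat}
S_t\subset\{u(\cdot,t)>-h\}\subset\Phi^S_t(S^{(R_0+h)})\subset S_{t+h}.
\end{equation}

Part (i). Lemma \ref{l.grow} gives $m_S\le T_0(1+d(\cdot,S))$, and \eqref{e.discs} gives the lower bound. By \eqref{e.nofat} and (V2), $m_S$ is locally Lipschitz with $|Dm_S|\le e^{\Lambda m_S}$. For the forcing $c_S$, the function $\mathbf 1_{\{m_S\le t\}}$ is a subsolution. By \eqref{e.nofat}, $\mathbf 1_{\{m_S<t\}}$ is the lower relaxed limit of $\mathbf 1_{\{u>-h\}}$, so it is a supersolution. Thus $m_S$ solves \eqref{e.arrival} outside $S^{(R_0+3)}$. Within distance $R_0+R_1+5$ of $S$, the bound $e^{\Lambda m_S}$ is universal. At almost every other point Proposition \ref{p.lip} applies.

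Part (ii). The first inclusion follows from monotonicity. Let $C_0=R_0+4+(\Lambda+1)T_0$. By Lemma \ref{l.grow} and \eqref{e.discs}, the solution of \eqref{e.flow} with data $-(d(\cdot,S^{(C_0)})\wedge1)$ vanishes on $S^{(R_0+4)}$ at all times. It therefore also solves the equation with forcing $c_S$. Hence $\Phi_t(S^{(C_0)})=\Phi^S_t(S^{(C_0)})\supset S_t$.

Part (iii). The first two statements follow from $c_S\le c_{S'}$ and the semigroup property. If $S'\subset S_a$, then (i) and (ii) give $S'_t\subset\Phi_t(S_{a+NC_0})\subset S_{t+a+NC_0}$.

Part (iv). For compact $S$ and small $h$, the set $S_{t+h}$ lies in the interior of $(S_t)^{(1)}$. Up to time $t$, the solution $u\vee(-h)$ is constant outside $S_{t+h}$. So it remains a solution after the change of $c$. The last statement follows from \eqref{e.nofat} applied to $S\cap\bar B_n$, together with the continuity in (V2).
\end{proof}

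\subsection{Localized comparison}
The Lipschitz bound lets us bend a solution, at the price of a small change of speed.

\begin{proposition}\label{p.local}
There is a universal $C_1$ with the following property. Let $m,w$ be $N$-Lipschitz on $\R^2$, and respectively a subsolution and a supersolution of \eqref{e.arrival} in a bounded open set $U$. Let $\phi(x)=\sigma(\langle x-x_0\rangle-1)$ with $\sigma>0$. If $0\le\theta\le1-C_1\omega(\sigma)$, then
\[\max_{\bar U}(\theta m-w-\phi)\le\max_{\partial U}(\theta m-w-\phi)+1 .\]
\end{proposition}
The proof is in Appendix \ref{a.local}. We mostly use the following consequence.

\begin{corollary}\label{c.local}
Let $m,w$ be as above with $U=B_r(y)$. Let $\delta\ge1/r$ and $0\le\theta\le1$. If
\[\theta(m(x)-m(y))\le w(x)-w(y)+\delta r\quad\hbox{on }\partial B_r(y),\]
then $\theta\ge1-C\omega(\delta)$.
\end{corollary}
\begin{proof}
We may assume $\delta\le\frac14$, so that $r\ge4$. Take $x_0=y$ and $\sigma=4\delta$. Then $\phi\ge3\delta r$ on $\partial B_r(y)$. The value of $\theta m-w-\phi$ at $y$ exceeds its boundary values by at least $2$, so $\theta>1-C_1\omega(4\delta)$.
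\end{proof}

\section{Homogenization in Ergodic Media}\label{s.ergodic}

\subsection{Upper and lower slopes}
Call $B_r(y)$ an \emph{upper $(p,\delta)$-disc} for $c$ if some $N$-Lipschitz function $m$ solves \eqref{e.arrival} in $B_r(y)$ and satisfies
\[m(x)-m(y)\le p\cdot(x-y)+\delta r\quad\hbox{in }B_r(y).\]
Lower discs are defined by the inequality $m(x)-m(y)\ge p\cdot(x-y)-\delta r$.

Let $\A^+(c)$ be the set of $p$ such that, for every $\delta>0$, there are upper $(p,\delta)$-discs $B_{r_n}(y_n)$ with $r_n\to\infty$ and $|y_n|/r_n$ bounded. Define $\A^-(c)$ in the same way with lower discs. Both are closed subsets of $\bar B_N$, and both are unchanged when $c$ is translated.

Suppose that $m_n$ are $N$-Lipschitz solutions in $\ep_n^{-1}U$, with $U$ open and $\ep_n\to0$. Suppose also that $\ep_nm_n(\cdot/\ep_n)\to\bar m$ locally uniformly. Directly from the definitions, the super- and subdifferentials of $\bar m$ satisfy
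\begin{equation}\label{e.jets}
D^\pm\bar m(x)\subset\A^\pm(c)\qquad(x\in U).
\end{equation}

For compact $E\subset\R^2$ and positive integers $j,M,k$, let $G(E,j,M,k)$ be the set of media with no upper $(q,1/j)$-disc $B_r(y)$ such that $q\in E$, $r\ge k$ and $|y|\le Mr$. By Arzel\`a--Ascoli and stability, its complement is a countable union of closed sets. Compactness of $E$ gives
\begin{equation}\label{e.G}
\{c:\A^+(c)\cap E=\emptyset\}=\bigcup_j\bigcap_M\bigcup_kG(E,j,M,k).
\end{equation}
So this invariant event is Borel, and it has probability $0$ or $1$. Apply this to rational closed discs $E$, and argue likewise for $\A^-$. We obtain deterministic compact sets $\A^\pm$ and a set $\Omega_0\subset\Omega$ of full probability on which $\A^\pm(c)=\A^\pm$.

The function $-\langle x-y\rangle/(\Lambda+1)$ is a subsolution of \eqref{e.arrival}. By Lemma \ref{l.comp}, solutions in $B_r(y)$ satisfy $m(y)\ge\min_{\partial B_r(y)}m+(r-1)/(\Lambda+1)$. Hence
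\begin{equation}\label{e.away}
|p|\ge1/(\Lambda+1)\qquad(p\in\A^-).
\end{equation}

\subsection{Correctors}
A \emph{corrector with slope $q$} is an $N$-Lipschitz solution $w$ of \eqref{e.arrival} in $\R^2$ with $w(x)=q\cdot x+o(|x|)$ at infinity. Let $\Rc$ be the closure of the set of all slopes of correctors for media in $\Omega_0$. No measurable choice of correctors will be needed. Clearly $\Rc\subset\A^+\cap\A^-$.

\begin{lemma}\label{l.ray}
If $q\in\Rc$ and $p\in\A^\pm\setminus\{0\}$, then $\pm(|p|-|q|)\le C\omega(|\hat p-\hat q|)$.
\end{lemma}
\begin{proof}
By continuity we may assume that $q$ is the slope of a corrector $w$ for some $c\in\Omega_0$. Let $p\in\A^+=\A^+(c)$ with $\theta:=|q|/|p|<1$. Take upper $(p,\delta)$-discs $B_{r_n}(y_n)$ as in the definition, with solutions $m_n$. On these discs $w(x)=q\cdot x+o(r_n)$. So for large $n$,
\[\theta(m_n(x)-m_n(y_n))\le w(x)-w(y_n)+(N|\hat p-\hat q|+2\delta)r_n\quad\hbox{on }\bar B_{r_n}(y_n).\]
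Apply Corollary \ref{c.local} and let $\delta\to0$. For $p\in\A^-$ with $\theta:=|p|/|q|<1$, exchange the roles of $m_n$ and $w$.
\end{proof}

The next proposition is the central step.

\begin{proposition}\label{p.exposed}
Let $\A$ be $\A^+$ or $\A^-$, and let $p\in\A$. Suppose there is a unit vector $v$ such that $(q-p)\cdot v<0$ for all $q\in\A\setminus\{p\}$ near $p$. Then $p\in\Rc$.
\end{proposition}
\begin{proof}
We treat $\A^+$. The argument uses only that solutions are preserved by translations, addition of constants and limits. For $\A^-$ it applies to the negatives of solutions. It suffices to find, for each small $\rho\in(0,1)$, a medium in $\Omega_0$ with a corrector whose slope lies in $\bar B_\rho(p)$.

1. By compactness there is $\eta\in(0,1)$ such that
\[E=\{q:|q-p|=\rho,\ (q-p)\cdot v\ge-\eta\}\]
is disjoint from $\A^+$. By \eqref{e.G}, each $c\in\Omega_0$ belongs to $\bigcup_kG(E,j,j,k)$ for all large $j$. So we can fix $j$ and then $k$ such that $G=G(E,j,j,k)$ has $\P(G)>1-\eta/8$.

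Fix $c\in\Omega_0$ for which the spatial ergodic theorem holds for $\mathbf 1_G$ and for all continuous functions on $\Omega$. Let $\delta=\min\{\rho/12,\eta/64\}$. Take upper $(p,\delta)$-discs $B_{r_n}(y_n)$, with solutions $m_n$, such that $r_n\to\infty$ and $y_n/r_n$ converges. Set
\[f(x)=m_n(x)-m_n(y_n)-p\cdot(x-y_n),\qquad g(z)=\max_{y\in\bar B_{r_n}(y_n)}\big(f(y)-\rho|y-z|\big).\]
The function $g$ is $\rho$-Lipschitz, and $-\rho|z-y_n|\le g(z)\le\delta r_n$. Consider the rectangle
\[Q_n=\{y_n-av+bv^\perp:0\le a\le r_n/8,\ |b|\le\delta r_n\}\subset B_{r_n/4}(y_n).\]
Integrating in the direction $v$ and using the two bounds on $g$, we find
\begin{equation}\label{e.avg}
\frac1{|Q_n|}\int_{Q_n}Dg\cdot v\ge-16\delta\ge-\frac\eta4 .
\end{equation}

2. Let $z\in Q_n$ be a point of differentiability of $g$. Let $y$ be a maximizer in the definition of $g(z)$, and let $L=|y-z|$. Then $L\le|z-y_n|+\delta r_n/\rho\le r_n/3$, so $B_L(y)\subset B_{r_n}(y_n)$.

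Suppose that $L\ge jk$, and put $\nu=(y-z)/L$. Then $Dg(z)=\rho\nu$. For $x\in B_L(y)$,
\[f(x)-f(y)\le\rho(|x-z|-|y-z|)\le\rho\nu\cdot(x-y)+\frac{|x-y|^2}{2L}.\]
Thus $B_{L/j}(y-z)$ is an upper $(p+\rho\nu,1/j)$-disc for the medium $c(z+\cdot)$. If this medium belongs to $G$, then $p+\rho\nu\notin E$. This means that $Dg(z)\cdot v<-\eta$.

Suppose instead that $L<jk$. Since $f$ is $2N$-Lipschitz, $g(z)\le f(z)+2Njk$. Hence
\begin{equation}\label{e.cone}
m_n(z+x)-m_n(z)\le p\cdot x+\rho|x|+2Njk\qquad(|x|\le r_n/2).
\end{equation}

Let $\alpha_n$ be the proportion of $z\in Q_n$ which satisfy \eqref{e.cone}. The rectangles $Q_n/r_n$ converge to a fixed rectangle. By the ergodic theorem, for large $n$ the proportion of $z\in Q_n$ with $c(z+\cdot)\notin G$ is at most $\eta/8$. Since $Dg\cdot v\le1$, \eqref{e.avg} gives
\[-\eta/4\le-\eta+2(\alpha_n+\eta/8),\qquad\hbox{that is,}\qquad\alpha_n\ge\eta/4 .\]

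3. Choose $z$ uniformly in $Q_n$ and consider the random pair
\[\big(c(z+\cdot),\ m_n(z+\cdot)-m_n(z)\big).\]
It takes values in a compact metric space. Along a subsequence it converges in law to a pair $(c',w)$. By the ergodic theorem $c'$ has law $\P$, so $c'\in\Omega_0$ almost surely. By stability, $w$ is almost surely an $N$-Lipschitz solution in $\R^2$ for the medium $c'$.

Both sides of $Q_n$ tend to infinity, so $w$ has stationary increments. The ergodic theorem, applied to the bounded stationary field $Dw$, gives $w(x)=q\cdot x+o(|x|)$ almost surely, for a random vector $q$. By Step 2 and the portmanteau theorem, with probability at least $\eta/4$,
\[w(x)\le p\cdot x+\rho|x|+2Njk\quad\hbox{for all }x.\]
On this event $|q-p|\le\rho$.
\end{proof}

In particular:
\begin{equation}\label{e.max}
\hbox{for $v\in\R^2$ and $\eta>0$, local maximizers of $q\cdot v+\eta|q|^2$ on $\A^\pm$ lie in $\Rc$.}
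\end{equation}
Indeed, if $p$ is such a point, then $(q-p)\cdot(v+2\eta p)\le-\eta|q-p|^2$ for nearby $q\in\A^\pm$. If $v+2\eta p=0$, then $p$ is isolated and any unit vector will do.

\subsection{The effective speed and its regularity}

\begin{proposition}\label{p.H}
There is $\bar c:\Sph\to[1/C,C]$ with modulus of continuity $C\omega$ such that $\bar H(p)=\bar c(\hat p)|p|$ satisfies $\bar H\le1$ on $\A^+$ and $\bar H\ge1$ on $\A^-$.
\end{proposition}
\begin{proof}
The set $\hat\Rc$ of directions of points of $\Rc$ is closed, by \eqref{e.away}. On it define $\bar c(\hat q)=1/|q|$. By Lemma \ref{l.ray} this is well defined and has modulus $C\omega$. The same lemma gives both required inequalities on the rays through $\Rc$.

We next bound the size of the gaps in $\hat\Rc$. Fix $c\in\Omega_0$ and let $\bar m$ be a subsequential limit of $\ep m_{\{0\}}(\cdot/\ep)$. Then $\bar m(0)=0$ and $\bar m(x)\ge|x|/C$. By \eqref{e.jets}, $D\bar m\in\A^+$ almost everywhere. Hence $\max_{q\in\A^+}q\cdot e\ge1/C$ for each $e\in\Sph$. Letting $\eta\to0$ in \eqref{e.max} gives $\max_{q\in\Rc}q\cdot e\ge1/C$. So $\Rc$ is nonempty, and each component of $\Sph\setminus\hat\Rc$ is an arc of angle at most $\pi-1/C$.

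Consider such an arc, with endpoints $\hat q_1,\hat q_2$, where $q_i\in\Rc$. Let $\mathcal K$ be the closed cone spanned by $q_1$ and $q_2$. Let $v$ solve $v\cdot q_1=v\cdot q_2=1$, and define $\bar H(p)=v\cdot p$ on $\mathcal K$.

Suppose that $v\cdot p>1$ for some $p\in\A^+\cap\mathcal K$. On $\A^+\cap\partial\mathcal K$ we know that $v\cdot q\le1$. So for small $\eta$, the maximum of $q\cdot v+\eta|q|^2$ over $\A^+\cap\mathcal K$ is attained in the interior of $\mathcal K$. By \eqref{e.max} the maximizer belongs to $\Rc$, which contradicts the choice of the arc. Hence $\bar H\le1$ on $\A^+\cap\mathcal K$. The same argument with $-q\cdot v+\eta|q|^2$ gives $\bar H\ge1$ on $\A^-\cap\mathcal K$.

Finally let $\alpha=|\hat q_1-\hat q_2|$. We have $|v\cdot(\hat q_1-\hat q_2)|\le C\omega(\alpha)$, $|v\cdot(\hat q_1+\hat q_2)|\le C$ and $|\hat q_1+\hat q_2|\ge1/C$. Thus $|v|\le C\omega(\alpha)/\alpha$. Since $\omega(s)/s$ decreases, $\bar c$ has modulus $C\omega$ on the closed arc. On it, $\bar c$ is at least the smaller of its two endpoint values. Any arc of $\Sph$ splits into at most three pieces, each of which lies in one closed gap or has both endpoints in $\hat\Rc$. This gives the modulus on $\Sph$.
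\end{proof}

\subsection{Proof of Theorem \ref{t.main}}
Fix $c\in\Omega_0$. For nonempty closed $S$ put $m^\ep_S(x)=\ep m_{S/\ep}(x/\ep)$. Let $\bar m_S$ be the arrival time from $S$ for \eqref{e.hom}.

By Theorem \ref{t.reg}(i), the family $m^\ep_S$ is precompact, and each limit $\bar m\ge0$ vanishes exactly on $S$. By \eqref{e.jets} and Proposition \ref{p.H}, $\bar m$ is a viscosity solution of $\bar H(D\bar m)=1$ outside $S$. So $(t-\bar m)\wedge0$ solves the equation in \eqref{e.hom}, and its zero superlevel set at $t=0$ is $S$. By (V3), $\{\bar m\le t\}$ is the evolution of $S$. Thus $m^\ep_S\to\bar m_S$ locally uniformly.

Let $E_a=\{u_0\ge a\}$, and let $\omega_0$ be a modulus of continuity of $u_0$. Theorem \ref{t.reg}(ii) and (V3) give
\begin{equation}\label{e.levels}
\begin{gathered}
u^\ep(x,t)\ge a\ \Longrightarrow\ m^\ep_{E_a}(x)\le t\ \Longrightarrow\ u^\ep(x,t)\ge a-\omega_0(C\ep),\\
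\bar u(x,t)\ge a\iff\bar m_{E_a}(x)\le t .
\end{gathered}
\end{equation}
Let $(x_\ep,t_\ep)\to(x,t)$. The first implication gives $\limsup u^\ep(x_\ep,t_\ep)\le\bar u(x,t)$. If $a<\bar u(x,t)$, then either $\bar m_{E_a}(x)<t$, or $t=0$ and $x$ is interior to $E_a$. In both cases $m^\ep_{E_a}(x_\ep)\le t_\ep$ for small $\ep$. The second implication gives $\liminf u^\ep(x_\ep,t_\ep)\ge a$. \qed

\section{Estimate of the Random Fluctuations}\label{s.fluct}
From now on $c$ has range of dependence $1$. The next estimate uses Kesten's martingale method \cite{K}, in the form developed in \cite{AC,F}. For positive forcing it is essentially \cite[Proposition 4.1]{F}. We include the short proof in our setting.

\begin{proposition}\label{p.fluct}
For nonempty closed $S$, $x\in\R^2$ and $\lambda>0$,
\[\P\big(|m_S(x)-\E m_S(x)|>\lambda(1+d(x,S))^{1/2}\big)\le2e^{-\lambda^2/C}.\]
\end{proposition}
\begin{proof}
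By Theorem \ref{t.reg}(iv) we may take $S$ compact. For integers $k\ge0$, let $A_k$ be the union of the closed unit lattice squares which meet $(S_k)^{(1)}$. It takes countably many values. By the same part of the theorem, the event $\{A_k=A\}$ is determined by $c|_A$. On this event, so are $A_0,\dots,A_k$ and $m_S\wedge k$. Therefore the $\sigma$-algebras
\[\mathcal G_k=\sigma\big(\{A_k=A\}\cap E:\ A\hbox{ a finite union of squares},\ E\in\mathcal F(A)\big)\]
form a filtration.

Since $S_k\subset A_k\subset S_{k+C}$, Theorem \ref{t.reg}(iii) gives
\[|m_S(x)-m_S(x)\wedge k-m_{A_k}(x)|\le C.\]
For fixed $A$, the forcing $c_A$ depends only on $c$ outside $A^{(R_0+1)}$. So $m_A(x)$ is independent of $\mathcal F(A)$. With $\psi(A)=\E m_A(x)$ and $X_k=\E[m_S(x)\mid\mathcal G_k]$, we obtain
\[|X_k-m_S(x)\wedge k-\psi(A_k)|\le C .\]
By \eqref{e.discs}, $A_k\subset A_{k+1}\subset A_k^{(C)}$. Theorem \ref{t.reg}(i) and (iii) then give $|\psi(A_{k+1})-\psi(A_k)|\le C$. Hence $|X_{k+1}-X_k|\le C$. As $A_0$ is deterministic, $|X_0-\E m_S(x)|\le C$. Finally $X_k=m_S(x)$ once $k\ge Nd(x,S)$. Azuma's inequality completes the proof.
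\end{proof}

\section{Estimate of the Deterministic Part of the Error}\label{s.det}

\subsection{Flat fronts}
As in \cite{AC,F}, we show that the expected arrival time is almost additive. Proposition \ref{p.local} reduces the region that has to be controlled to polynomial size.

\begin{proof}[Proof of Theorem \ref{t.rate}(i)]
By Lemma \ref{l.grow}, $\Phi_{kT_0}(\Pi(e))\supset\Pi(e)+ke$. So Theorem \ref{t.reg}(ii) gives $m_{\Pi(e)}\le m\le m_{\Pi(e)}+C$, and we may replace $m$ by $m_{\Pi(e)}$. The fluctuation bound is then Proposition \ref{p.fluct}.

Let $\mu(t)=\E m(te)$ and $m'=m_{\Pi(e)+te}$, with $t$ large. By stationarity, $\E m'(2te)=\mu(t)$ and $\E m(y)=\mu(t)$ whenever $y\cdot e=t$. Set
\[X=\max\{|m(y)-\mu(t)|:\ y\cdot e=t,\ |y-te|\le t^4\}.\]
Proposition \ref{p.fluct}, a union bound on a unit net and the Lipschitz estimate give $\E X\le C(t\log t)^{1/2}$.

Apply Proposition \ref{p.local} to the pairs $(m,m')$ and $(m',m)$, with
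\[U=\{x\cdot e>t+R_0+3\}\cap B_{t^4}(2te),\quad x_0=2te,\quad\sigma=t^{-2},\quad\theta=1-1/t .\]
On the flat part of $\partial U$ we have $|m-\mu(t)|\le X+C$ and $0\le m'\le C$. On the curved part $\phi\ge t^2-1$, while $0\le m-m'\le Ct$ by Theorem \ref{t.reg}(iii). Since $\mu(t)$, $m(2te)$ and $m'(2te)$ are at most $Ct$, we conclude that
\[|m(2te)-m'(2te)-\mu(t)|\le X+C .\]
Taking expectations gives
\[\Big|\frac{\mu(2t)}{2t}-\frac{\mu(t)}t\Big|\le C\Big(\frac{\log t}t\Big)^{1/2}.\]
Sum this over $t,2t,4t,\dots$. The limit of $\mu(t)/t$ is $1/\bar c(e)$, by Section \ref{s.ergodic} and bounded convergence.
\end{proof}

\subsection{General initial data}
We use flat fronts as local barriers in a doubling argument of Crandall--Lions type \cite{CL}.

\begin{proof}[Proof of Theorem \ref{t.rate}(ii)]
Constants in this proof may depend on $k$. We may assume that $\|Du_0\|_\infty=1$. Since $|u^\ep-\bar u|\le C$ for $t\le1$ by \eqref{e.levels}, we may also assume that $R=1/\ep$ is large. Put
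\[\delta=R^{-1/4},\qquad r=R^{1/2}\log R,\qquad\ell=r/\delta,\]
so that $\delta r=(r\log R)^{1/2}$.

1. Consider the functions $m_{\Pi(e)+y-2re}$, for $y\in\mathbb Z^2\cap B_{2R^2}$ and $e$ in a $1/R$-net of $\Sph$. Apply part (i) to them at the lattice points of $B_{r+2}(y)$, and take a union bound. With probability at least $1-R^{-k}$ the following holds. For every $y\in B_{R^2}$ and every $q$ with $\bar H(q)=1$, there is an $N$-Lipschitz solution $w$ of \eqref{e.arrival} in $B_r(y)$ with
\begin{equation}\label{e.flat}
|w(x)-w(y)-q\cdot(x-y)|\le C\delta r\quad\hbox{in }B_r(y).
\end{equation}
We work on this event.

2. We claim that for every nonempty closed $S$,
\begin{equation}\label{e.general}
|m_S\wedge2R-\bar m_S\wedge2R|\le CR^{3/4}\log R\quad\hbox{in }B_R .
\end{equation}
Both truncations are subsolutions of the respective arrival time equations. Indeed, composition with a smooth function whose derivative lies in $(0,1]$ preserves subsolutions, and we can pass to the limit.

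Let $\theta=1-K\omega(\delta)$ with $K$ a large constant, and let $m=m_S\wedge2R$. Suppose that
\[\theta m(x)-\bar m_S(y)-\frac{|x-y|^2}{2\ell}-\delta|x|\]
has a maximum greater than $K\ell$, attained at $(x_0,y_0)$. Then $|x_0|\le2R/\delta<R^2$, $|x_0-y_0|\le N\ell$ and $d(x_0,S)\ge K\ell/N$. For large $K$, it follows that $y_0\notin S$ and that $m$ is a subsolution in $B_r(x_0)$. The vector $p=(x_0-y_0)/\ell$ belongs to $D^-\bar m_S(y_0)$, so $\bar H(p)\ge1$. Maximality in $x$ gives
\[\theta(m(x)-m(x_0))\le p\cdot(x-x_0)+2\delta r\quad\hbox{in }B_r(x_0).\]
Divide by $\bar H(p)$ and use \eqref{e.flat} with $q=p/\bar H(p)$. Corollary \ref{c.local} yields $\theta\ge\theta/\bar H(p)\ge1-C\omega(\delta)$, which is false for large $K$. So the maximum is at most $K\ell$. Taking $x=y\in B_R$ gives $m\le\bar m_S+C(\ell+\omega(\delta)R)$. This is one half of \eqref{e.general}.

For the other half, maximize
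\[\theta(\bar m_S\wedge2R)(y)-m_S(x)-\frac{|x-y|^2}{2\ell}-\delta|x|.\]
If the maximum exceeds $K\ell$, then $y_0$ and $B_r(x_0)$ are again far from $S$. Now $p=(y_0-x_0)/\ell$ satisfies $\bar H(p)\le\theta$, and
\[m_S(x)-m_S(x_0)\ge p\cdot(x-x_0)-2\delta r\quad\hbox{in }B_r(x_0).\]
Write $p=\bar H(p)q$ with $\bar H(q)=1$, and take $w$ from \eqref{e.flat}. Corollary \ref{c.local} for the pair $(w,m_S)$ gives $\bar H(p)\ge1-C\omega(\delta)$. This is the same contradiction, and \eqref{e.general} follows.

3. Let $\Delta=C\ep^{1/4}|\log\ep|<1$. After rescaling, \eqref{e.general} says that $|m^\ep_S\wedge2-\bar m_S\wedge2|\le\Delta$ in $B_1$, for all $S$. Both functions vanish on $S$. By \eqref{e.levels},
\[\bar u(x,(t-\Delta)_+)-C\ep\le u^\ep(x,t)\le\bar u(x,t+\Delta)\quad\hbox{on }B_1\times[0,1].\]
Since $|\bar u_t|\le C$, the proof is complete.
\end{proof}

\appendix
\section{Localized comparison}\label{a.local}
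As in the localization arguments of \cite{AC,F}, we double variables. We use a Gaussian-type penalty in place of a power. We also keep a term of good sign, which comes from the difference in curvature between parallel curves.

\begin{proof}[Proof of Proposition \ref{p.local}]
1. Let $\varrho=5\sigma$ and $P(z)=\frac{\varrho^2}8(e^{|z|^2/(2\varrho^2)}-1)$. Let $(x,y)$ maximize
\[\Psi(x,y)=\theta m(x)-\phi(x)-w(y)-P(x-y)\]
on $\bar U\times\bar U$, and put $d=|x-y|$. From $\Psi(x,y)\ge\Psi(x,x)$ we get $P(x-y)\le Nd$, and hence $d\le C\omega(\sigma)$. The hypothesis forces $\omega(\sigma)\le1/C_1$. So for large $C_1$ we have $(N+\sigma+\Lambda)d\le\frac12$.

If $x$ or $y$ lies on $\partial U$, the Lipschitz bounds now give the conclusion. Suppose that both lie in $U$. We show that $1-\theta\le C\omega(\sigma)$, which is a contradiction for large $C_1$.

2. By \cite[Theorem 3.2]{CIL}, for each $\iota>0$ there are matrices $X,Y$ with
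\[(DP,X)\in\bar J^{2,+}(\theta m-\phi)(x),\qquad(DP,Y)\in\bar J^{2,-}w(y),\]
such that for all $a,b\in\R^2$,
\begin{equation}\label{e.sums}
Xa\cdot a-Yb\cdot b\le D^2P\,(a-b)\cdot(a-b)+\iota(|a|^2+|b|^2).
\end{equation}
The derivatives of $P$ are taken at $x-y$. The vectors used below are bounded independently of $\iota$, so we omit the last term, letting $\iota\to0$ in the resulting scalar inequalities.

If $d=0$, then $DP=0$ and $-Y\le I/8$, which contradicts the supersolution inequality. So $d>0$. With $\nu=(x-y)/d$ and $p=\frac d8e^{d^2/(2\varrho^2)}$,
\[DP=p\nu,\qquad D^2P=\frac pdI+\frac{pd}{\varrho^2}\,\nu\otimes\nu .\]
Here $p\le N$, because $w$ is $N$-Lipschitz. The supersolution inequality reads
\[-Y\nu^\perp\cdot\nu^\perp\ge k:=1-c(y)p .\]
Taking $a=0$ in \eqref{e.sums} gives $k\le p/d$. Thus $1\le p/d+\Lambda p\le2p/d$, which forces $d\ge\varrho$. Consequently
\begin{equation}\label{e.pbounds}
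p\ge\tfrac52\sigma,\qquad k\le\frac pd\le\frac{pd}{\varrho^2}.
\end{equation}

3. Let $a=\alpha\nu^\perp+\beta\nu$ be a unit vector orthogonal to the nonzero vector $p\nu+D\phi(x)$. Then $|\beta|\le\sigma/p\le\frac25$. The function $\theta m$ is a subsolution with right side $\theta$, and $|D\phi|,|D^2\phi|\le\sigma$. Hence
\[Xa\cdot a\ge c(x)|p\nu+D\phi(x)|-\theta-\sigma\ge1-\theta-k-C(d+\sigma).\]
Use \eqref{e.sums} with this $a$ and with $b=\alpha(1+kd/p)\nu^\perp$. We obtain
\[1-\theta-k-C(d+\sigma)+k\alpha^2\Big(1+\frac{kd}p\Big)^2\le\alpha^2\frac{k^2d}p+\beta^2\Big(\frac pd+\frac{pd}{\varrho^2}\Big).\]
Since $\alpha^2+\beta^2=1$, this and \eqref{e.pbounds} give
\[1-\theta+\alpha^2\frac{k^2d}p\Big(1+\frac{kd}p\Big)\le C(d+\sigma)+3\beta^2\frac{pd}{\varrho^2}\le C(d+\sigma)+\frac3{25}\,\frac dp .\]
We have $\alpha^2\ge\frac12$, $1+kd/p\ge1-\Lambda d\ge\frac12$ and $k^2\ge\frac12-\Lambda^2p^2$. So the term added to $1-\theta$ on the left is at least $d/(8p)-Cd$. Since $\frac18>\frac3{25}$, we conclude that $1-\theta\le C(d+\sigma)\le C\omega(\sigma)$.
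\end{proof}

\end{document}
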